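\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\F}{\mathbb{F}_2}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\tmf}{\mathit{tmf}}
\newcommand{\Tmf}{\mathit{Tmf}}
\newcommand{\TMF}{\mathit{TMF}}
\newcommand{\MString}{\mathit{MString}}
\newcommand{\BString}{\mathit{BString}}
\newcommand{\tH}{\widehat{H}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sq}{Sq}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title[Characteristic numbers and string cobordism]
{$\TMF$-characteristic numbers do not determine string cobordism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
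By a theorem of Anderson, Brown and Peterson, a spin manifold bounds if its Stiefel-Whitney numbers and $KO$-characteristic numbers vanish. In this paper we show that the expected analogue for string manifolds is false. In every sufficiently large dimension there is a non-bounding string manifold whose Stiefel-Whitney numbers and $\TMF$-characteristic numbers, with any level structure, all vanish. The rank of the group of such classes grows faster than any polynomial in the dimension. As an application, the $2$-local string cobordism spectrum is not a wedge of suspensions of $H\F$ and of connective covers of periodic theories. We also show that it is not a wedge of suspensions of finitely many spectra whose cohomology is finitely generated over the Steenrod algebra.
\end{abstract}

\maketitle

\section{Introduction}

Characteristic numbers are the classical means of deciding whether a closed manifold bounds. For the oriented cobordism ring $\Omega_\ast^{SO}$, Stiefel-Whitney numbers and Pontryagin numbers are enough, by Wall \cite{Wall60}. For the spin cobordism ring $\Omega_\ast^{Spin}$, Stiefel-Whitney numbers and $KO$-characteristic numbers are enough, by Anderson, Brown and Peterson \cite{ABP67}. Their theorem comes from a $2$-local splitting of $\mathit{MSpin}$ into suspensions of the three spectra $ko$, $ko\langle 2\rangle$ and $H\F$. There are parallel results for spin$^c$ and spin$^h$ manifolds (cf. \cite{BMc23}).

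For the string cobordism ring $\Omega_\ast^{String}=\pi_\ast\MString$, the natural substitute for $KO$ is the spectrum $\TMF$ of topological modular forms, since the Witten genus lifts to an orientation $\MString\to \tmf\to \TMF$ \cite{AHR10}. Laures \cite{Lau16} raised the possibility that string cobordism is determined by Stiefel-Whitney numbers and by $\TMF$-characteristic numbers with suitable level structures. Han and Huang \cite{HH21} put forward a similar expectation, and confirmed it at dimension $24$, where the elliptic genus alone is a complete invariant. A companion conjecture, recorded in \cite{LO16, Tok24}, predicts a $2$-local splitting of $\MString$ into variants of $\tmf$ and spectra of lower chromatic height.

There is a good deal of evidence for this picture. The cohomology of $\tmf$ is a summand of that of $\MString$ \cite{BM80}, and the latter is induced from the subalgebra $A(2)$ of the Steenrod algebra \cite{Pen83}. Low dimensional computations point to a second summand related to $\TMF_0(3)$ \cite{GM95, MR09, DM10}. Devalapurkar proved that $\pi_\ast\MString\to\pi_\ast\tmf$ is onto \cite{Dev19}, and reduced the existence of a section $\tmf\to\MString$ at the prime $2$ to other conjectures \cite{Dev24}. After $K(2)$-localization, suitable extensions of $\MString$ split, by Laures and Schuster \cite{LS19} and by Tokic \cite{Tok24}.

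In this paper we show that the expected classification nevertheless fails. We use the widest notion of characteristic number. For a spectrum $E$, an {\it $E$-characteristic number} is a homomorphism
\[
\Omega_n^{String}\longrightarrow \pi_{n-k}E
\]
induced by a map of spectra $\MString\to\Sigma^kE$. When $E$ is a string oriented ring spectrum such as $\TMF$, these are the usual numbers obtained by integrating classes in $E^k(\BString)$. Call $E$ {\it $H\F$-null} if every map $\Sigma^kH\F\to E$, $k\in\Z$, is null. A module over a ring spectrum with trivial mod $2$ homology is $H\F$-null. This covers $H\mathbb{Q}$, $KO$, $KU$, the spectra $\TMF$ and $\Tmf$ with any level structure, and the Morava theories of every height. The spectra $MU$ and $BP$ are also $H\F$-null \cite[Section 4]{Rav84}.

Let $p(k)$ be the number of partitions of $k$. The main theorem is the following.

\begin{theorem}\label{mainthm}
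For every $n\geq 2^{77}$ there is a closed $n$-dimensional string manifold which does not bound a string manifold, although all its Stiefel-Whitney numbers and all its $\TMF$-characteristic numbers vanish.

More precisely, $\Omega_n^{String}$ contains an elementary abelian $2$-group $K_n$, of rank at least $p\big(\lfloor (n-2^{77})/32\rfloor\big)$, with the following properties.
\begin{enumerate}
\item All Stiefel-Whitney numbers vanish on $K_n$.
\item Every element $S^n\to\MString$ of $K_n$ extends over the unit $S^n\to\Sigma^nH\F$. Hence all $E$-characteristic numbers vanish on $K_n$, for every $H\F$-null spectrum $E$.
\item The Hurewicz homomorphism $K_n\to\tmf_n(\MString)$ is injective.
\end{enumerate}
\end{theorem}

Since $\pi_\ast\tmf\to\pi_\ast\TMF$ is injective at the prime $2$ \cite[Chapter 9]{BR21}, the characteristic numbers with values in connective $\tmf$ vanish on $K_n$ as well. By (2), the group $K_n$ also dies in every $K(r)$- or $E(r)$-localization of $\MString$. So there is no conflict with the $K(2)$-local results above. We have not tried to optimize the dimensions; the first example that the proof gives has dimension $2^{46}-4286$.

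The key to the proof is the Adams differential $d_2(w_2)=\alpha\beta g$ for $\tmf$. A class $z$ of degree $-1$ in the Tate cohomology of $A(2)$, with suitable coefficients, gives a map $\Sigma^nH\F\to\MString$. If this map is null on the bottom cell, then multiplication by $z$ commutes with $d_2$. We construct a class $z$ which annihilates the class corresponding to $w_2$ but not its differential. It is the transfer of a product of many homology classes coming from regular representations of elementary abelian $2$-groups. The details occupy Section \ref{sec: pfmain}.

Several ingredients go back to earlier work. The link between Tate cohomology over subalgebras of the Steenrod algebra and chromatic localization is due to Mahowald and Rezk \cite{MR99}. Products involving negative Tate cohomology were studied for finite groups by Benson and Carlson \cite{BC92}. Detecting classes on exterior subalgebras containing $\Sq(0,2)$ is the method of Margolis, Priddy and Tangora \cite{MPT71}. Our homology classes are modelled on the ten-cell module of Davis and Mahowald \cite{DM10}.

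Theorem \ref{mainthm} has an immediate consequence for the splitting conjecture.

\begin{corollary}\label{splitcoro}
Let $\{Y_i\}$ be a family of spectra. Suppose that each $Y_i$ either is a suspension of $H\F$, or maps to an $H\F$-null spectrum injectively on homotopy groups. Then no map $\MString_{(2)}\to\prod_iY_i$ is injective on homotopy groups. In particular, $\MString_{(2)}$ is not a retract of $\bigvee_iY_i$. \hfill$\Box$
\end{corollary}

The $Y_i$ may be arbitrary suspensions of the $2$-localizations of $H\Z$, $BP$, $\tmf$, and of any connective covers of $KO$, $KU$, $\TMF$ or $\Tmf$, with any level structure. One might hope to rescue the conjecture with less familiar variants of $\tmf$, such as Adams covers. Our construction shows that no finite list of these is enough.

\begin{theorem}\label{finitethm}
The module $H^\ast(\MString;\F)$ is not a direct sum of suspensions of finitely many finitely generated modules over the Steenrod algebra. Hence $\MString_{(2)}$ is not a wedge of suspensions of finitely many spectra with finitely generated cohomology over the Steenrod algebra.
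\end{theorem}

Here each module in the finite list may occur infinitely often, as it does for $\mathit{MSpin}$. Theorem \ref{finitethm} is proved in Section \ref{sec: pffinite}. We do not decide whether $\tmf$ itself is a $2$-local summand of $\MString$, or whether the Hurewicz homomorphism $\Omega_\ast^{String}\to\tmf_\ast(\MString)$ is injective.

\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\section{Preliminaries}\label{sec: prelim}

This section fixes the algebraic notation and states the known results that we use. Homology and cohomology have coefficients in $\F$, and we write $X=\MString$. Background on the Steenrod algebra $A$ and on stable module categories can be found in \cite{Mar83}.

The dual of $A$ is $A_\ast=\F[\xi_1,\xi_2,\ldots]$, with $\Delta\xi_n=\sum_i\xi_{n-i}^{2^i}\otimes\xi_i$. We use the sub-Hopf algebras $B\subset\Lambda\subset\Gamma=A(2)$ with duals
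\[
\Gamma_\ast=\F[\xi_1,\xi_2,\xi_3]/(\xi_1^8,\xi_2^4,\xi_3^2),\quad
\Lambda_\ast=\F[\xi_2,\xi_3]/(\xi_2^4,\xi_3^2),\quad
B_\ast=\F[\xi_2]/(\xi_2^4).
\]
The algebra $\Lambda$ is exterior on $Q_1$, $P=\Sq(0,2)$ and $Q_2$, of degrees $3$, $6$ and $7$. The algebra $B$ is exterior on $Q_1$ and $P$. The operations $Q_i$ are primitive, and
\begin{equation}\label{cartaneq}
P(ff')=P(f)f'+Q_1(f)Q_1(f')+fP(f').
\end{equation}
For a one-dimensional cohomology class $x$ of a space,
\begin{equation}\label{powereq}
Q_1x^k=kx^{k+3},\qquad Px^k=\binom{k}{2}x^{k+6},\qquad Q_2x^k=kx^{k+7}.
\end{equation}

Let $G$ be one of $B$, $\Lambda$, $\Gamma$. We regard a $G_\ast$-comodule $W$ as a $G$-module on which operations lower degree, and put $H^{s,t}(G;W)=\Ext_{G_\ast}^{s,t}(\F,W)$. We omit $W$ when $W=\F$. Then
\[
H^\ast(\Lambda)=\F[u,h,v],\qquad H^\ast(B)=\F[u,h],
\]
where $u=[\xi_2]$, $h=[\xi_2^2]$, $v=[\xi_3]$ have bidegrees $(1,3)$, $(1,6)$, $(1,7)$. Additively, $H^\ast(\Lambda;W)$ is the cohomology of the Koszul complex
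\begin{equation}\label{koszuleq}
W\otimes\F[u,h,v],\qquad \partial=\partial_0+vQ_2,\qquad \partial_0=uQ_1+hP,
\end{equation}
and restriction to $B$ is given by setting $v=0$. We write $\res_\Lambda$ and $\res_B$ for restriction to $\Lambda$ and to $B$.

The Tate cohomology $\tH^{s,t}(G;W)$ is defined for all integers $s$. It agrees with $H^{s,t}(G;W)$ for $s\geq1$, vanishes on free modules, and has cup products. The connecting homomorphism
\begin{equation}\label{shifteq}
\delta:\tH^{s-1,t}(G;(G_\ast/\F)\otimes W)\longrightarrow\tH^{s,t}(G;W)
\end{equation}
is an isomorphism. Its inverse is the external product with $\delta^{-1}(1)\in\tH^{-1,0}(G;G_\ast/\F)$. Every class in $\tH^{-1,n}(G;W)$ is the image of $\delta^{-1}(1)$ under a $G$-map $\Sigma^n(G_\ast/\F)\to W$, which is said to represent the class.

By change of rings,
\[
\begin{split}
\tH^\ast(B;W)&\cong\tH^\ast\big(\Lambda;\F[\xi_3]/(\xi_3^2)\otimes W\big),\\
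\tH^\ast(\Lambda;W)&\cong\tH^\ast\big(\Gamma;\F[\xi_1]/(\xi_1^8)\otimes W\big)
\end{split}
\]
for a $\Gamma$-module $W$. Restriction is induced by the units of the two truncated polynomial algebras. Taking the coefficient of $\xi_3$, respectively $\xi_1^7$, defines the transfers
\[
\tr_1:\tH^{s,t}(B;W)\to\tH^{s,t-7}(\Lambda;W),\qquad
\tr_2:\tH^{s,t}(\Lambda;W)\to\tH^{s,t-7}(\Gamma;W).
\]
If $W$ is a commutative $\Gamma$-algebra, they satisfy $\tr_i(\res(\lambda)\eta)=\lambda\tr_i(\eta)$. The long exact coefficient sequence gives the exact sequence
\begin{equation}\label{gysineq}
\tH^s(\Lambda;W)\xrightarrow{\ \res_B\ }\tH^s(B;W)\xrightarrow{\ \tr_1\ }\tH^s(\Lambda;W).
\end{equation}
For the second transfer we need the following.

\begin{proposition}\label{transferprop}
Let $W$ be a commutative $\Gamma$-algebra.
\begin{enumerate}
\item If $\eta\in\tH^\ast(\Lambda;W)$ and $v\eta=0$, then $v^7\res_\Lambda\tr_2(\eta)=h^7\eta$.
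\item The class $uh^9$ lies in the image of $H^{10,57}(\Gamma)\to H^{10,57}(B)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $O=\F[\xi_1]/(\xi_1^8)$. The substitution $\xi_1\mapsto\xi_1+\tau$ is a map of $\Gamma$-algebras $O\to O[\tau]/(\tau^8)$, where $\Gamma$ acts trivially on $\tau$. It induces a ring homomorphism
\[
\rho:\tH^\ast(\Lambda;W)\longrightarrow\tH^\ast(\Lambda;W)[\tau]/(\tau^8).
\]
The constant term of $\rho$ is the identity, and its coefficient of $\tau^7$ is $\res_\Lambda\tr_2$. In the cobar complex of $O$, the class $v$ is represented by
\[
(\xi_3+\xi_1^4\xi_2)\otimes1+(\xi_2^2+\xi_1^6)\otimes\xi_1+\xi_2\otimes\xi_1^4+\xi_1^2\otimes\xi_1^5\in\Gamma_\ast\otimes O.
\]
This is a cocycle, since it is the coboundary of $\xi_3+\xi_1^4\xi_2$ in the cobar complex of $\Gamma_\ast\supset O$. Substituting in the second factor and then setting $\xi_1=0$ gives
\[
\rho(v)=v+h\tau+u\tau^4.
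\]
If $v\eta=0$, then $v\rho(\eta)=(h\tau+u\tau^4)\rho(\eta)$. Hence $v^7\rho(\eta)=h^7\tau^7\eta$, and the coefficient of $\tau^7$ gives (1). For $W=\F$ we have $\rho(uh^2v^7)\equiv uh^9\tau^7$ modulo $v$. So $\tr_2(uh^2v^7)$ restricts to $uh^9$ on $B$, which is (2).
\end{proof}

The $E_2$-term of the Adams spectral sequence of $\tmf$ is $H^{\ast}(\Gamma)$. We need one differential in it.

\begin{theorem}[{\cite[Chapters 3 and 5]{BR21}}]\label{tmfthm}
The group $H^{10,57}(\Gamma)$ has order two. Its nonzero element $\alpha\beta g$ equals $d_2(w_2)$ for a class $w_2\in H^{8,56}(\Gamma)$.
\end{theorem}

The group $H^{8,56}(B)$ is zero. Together with Proposition \ref{transferprop} (2), this gives
\begin{equation}\label{reseq}
\res_B(w_2)=0,\qquad \res_B(\alpha\beta g)=uh^9.
\end{equation}

We turn to the homology of $X$. By Stong \cite{Sto63}, the map $H^\ast(BO)\to H^\ast(\BString)$ is onto, and its kernel is the smallest $A$-stable ideal containing the Stiefel-Whitney classes of degrees $1$, $2$ and $4$. In particular $\Sq^1$, $\Sq^2$ and $\Sq^4$ kill the Thom class. So the Thom isomorphism $H_\ast X\cong H_\ast(\BString)$ is an isomorphism of $\Gamma$-algebras, and we use it as an identification. The diagonal of $\BString$ then gives a map of $\Gamma$-algebras $H_\ast X\to H_\ast X\otimes H_\ast X$.

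\begin{theorem}[Pengelley \cite{Pen83}; see also \cite{Koc83}]\label{penthm}
There are a connected commutative $\Gamma_\ast$-comodule algebra $L$ and an isomorphism of $A_\ast$-comodule algebras
\[
H_\ast X\cong A_\ast\,\Box_{\Gamma_\ast}L.
\]
\end{theorem}

Let $\pr:H_\ast X\to L$ be the map of $\Gamma$-algebras given by the counit of $A_\ast$. The functor $A_\ast\Box_{\Gamma_\ast}-$ is exact. Filtering $L$ by degree, we see that $H_\ast X$ is free over
\[
A_\ast\Box_{\Gamma_\ast}\F=\F[\bar\xi_1^8,\bar\xi_2^4,\bar\xi_3^2,\bar\xi_4,\bar\xi_5,\ldots]
\]
on elements which $\pr$ sends to a basis of $L$. Therefore
\begin{equation}\label{kereq}
\text{$\ker(\pr)$ is generated as an ideal in degrees $8$, $12$, $14$ and $2^i-1$, $i\geq4$.}
\end{equation}
Restriction to $\Gamma$ followed by $\pr$ is a ring isomorphism
\begin{equation}\label{e2eq}
E_2(X)=\Ext_{A_\ast}(\F,H_\ast X)\longrightarrow H^\ast(\Gamma;H_\ast X)\longrightarrow H^\ast(\Gamma;L),
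\end{equation}
by which we identify the Adams $E_2$-term of $X$ with $H^\ast(\Gamma;L)$. On $E_2$-terms, the orientation $X\to\tmf$ is induced by the augmentation $\epsilon:L\to\F$. Let $w\in H^{8,56}(\Gamma;L)$ be the image of $w_2$ under the unit of $L$. By naturality,
\begin{equation}\label{weq}
\res_B(w)=0,\qquad \epsilon_\ast(d_2w)=\alpha\beta g.
\end{equation}

Finally, $A$ is injective as a graded module over itself. So the Adams spectral sequence for maps from $H\F$ to a connective spectrum of finite type is concentrated in filtration zero (see \cite{Mar74, Mar83}). In particular, homology gives a bijection
\begin{equation}\label{margoliseq}
[\Sigma^nH\F,X]\cong\Hom_{A_\ast}(\Sigma^nA_\ast,H_\ast X).
\end{equation}

\section{Proof of Theorem \ref{mainthm}}\label{sec: pfmain}

We first turn Tate classes into cobordism classes. Let $f:\Sigma^n(\Gamma_\ast/\F)\to L$ be a $\Gamma$-map. By Theorem \ref{penthm}, the composite
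\[
\Sigma^n(A_\ast/\F)\longrightarrow\Sigma^n(\Gamma_\ast/\F)\xrightarrow{\ f\ }L
\]
equals $\pr\circ\tilde f$ for a unique map of $A_\ast$-comodules $\tilde f:\Sigma^n(A_\ast/\F)\to H_\ast X$. By (\ref{margoliseq}), a unique map $\Sigma^nH\F\to X$ induces the composite of $\tilde f$ with the projection $A_\ast\to A_\ast/\F$. Let
\[
x(f)\in\pi_nX=\Omega_n^{String}
\]
be its restriction to the bottom cell. The class $x(f)$ is additive in $f$. It extends over $\Sigma^nH\F$, and its mod $2$ Hurewicz image is zero. The problem is to show that it can be nonzero.

\begin{proposition}\label{criterionprop}
Let $z\in\tH^{-1,n}(\Gamma;L)$ be represented by $f$. If $x(f)$ maps to zero in $\tmf_n(X)$, then
\[
d_2(z\lambda)=z\,d_2(\lambda)\qquad\text{for all }\lambda\in H^s(\Gamma;L),\ s\geq2.
\]
\end{proposition}

\begin{proof}
Put $Y=\tmf\wedge X$, and let $i:X\to Y$ be the map of $X$-modules given by the unit of $\tmf$. The induced map $i_\ast:E_2(X)\to E_2(Y)=H^\ast(\Gamma;H_\ast X)$ is the first map in (\ref{e2eq}), so it is injective.

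Let $J$ be the cofibre of the unit $S^0\to H\F$, so that $H_\ast J=A_\ast/\F$. By hypothesis, the composite $\Sigma^nH\F\to X\to Y$ factors through a map $\Sigma^nJ\to Y$. This map induces $i_\ast\tilde f$ in homology. Using the module structure of $Y$, we obtain
\[
\mu:\Sigma^nJ\wedge X\longrightarrow Y\wedge X\longrightarrow Y.
\]
In homology, $\mu$ sends $\xi\otimes x$ to $i_\ast(\tilde f(\xi)x)$.

The boundary map $\Sigma^{-1}J\wedge X\to X$ is the first stage of the canonical Adams tower of $X$, and the remaining stages form an Adams tower of $\Sigma^{-1}J\wedge X$. Hence the connecting homomorphism
\[
\delta:E_2^{s-1}(J\wedge X)\longrightarrow E_2^s(X)
\]
commutes with $d_2$, and is bijective for $s\geq2$. So $\mu_\ast\delta^{-1}$ commutes with $d_2$ in these filtrations.

Restrict to $\Gamma$ and apply the projections $A_\ast\to\Gamma_\ast$ and $\pr$. This carries $\delta$ to the isomorphism (\ref{shifteq}) for $W=L$. It carries the map $\xi\otimes x\mapsto\tilde f(\xi)x$ to the map $(\Gamma_\ast/\F)\otimes L\to L$ given by $\xi\otimes x\mapsto f(\xi)x$. Therefore
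\[
\mu_\ast\delta^{-1}(\lambda)=i_\ast(z\lambda).
\]
Since $i_\ast$ is injective and commutes with $d_2$, the proposition follows.
\end{proof}

It now suffices to find $z$ with $zw=0$ and $z\,d_2w\neq0$. We begin with the characteristic classes which will detect the second product.

Write the total Stiefel-Whitney class formally as $\prod_i(1+x_i)$. In $H^\ast(\BString)$, let $S_k=\sum_ix_i^k$, and let $E_{r,k}$ be the $r$-th elementary symmetric function of the $x_i^k$. For the Whitney sum coproduct, $S_k$ is primitive and $\Delta E_{r,k}=\sum_iE_{i,k}\otimes E_{r-i,k}$. Moreover,
\begin{equation}\label{digiteq}
S_k=0\quad\text{if $k>0$ has at most three nonzero binary digits.}
\end{equation}
Indeed, $S_1=S_3=S_7=0$ by connectivity. If $2^i$ occurs in the binary expansion of $k$, then $\Sq^{2^i}S_k=S_{k+2^i}$. So we can move the digits of $1$, $3$ or $7$ to any desired positions, beginning with the highest digit.

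Let $M\geq128$ be a power of $2$, and define
\[
a=S_{4M-2},\qquad b=S_{4M-5},\qquad c=E_{4,M-2},\qquad y=E_{4,M-3}+S_{M-3}S_{3M-9}.
\]

\begin{proposition}\label{classprop}
\begin{enumerate}
\item One has $Q_1b=Pc=a$ and $Q_2y=b$. All other values of $Q_1$, $P$, $Q_2$ on $a$, $b$, $c$ are zero.
\item The classes $1,a,b,c,y$ lie in a finite dimensional $\Lambda$-stable subcoalgebra $C(M)\subset H^\ast(\BString)$. Its positive degrees all have the form $rM-e$, with $1\leq r\leq4$, $0\leq e\leq12$ and $e\neq1$.
\end{enumerate}
\end{proposition}

\begin{proof}
If a derivation $\vartheta$ sends each $x_i^k$ to $x_i^{k+d}$, then
\begin{equation}\label{newtoneq}
\vartheta E_{r,k}=\sum_{i=1}^rS_{ik+d}\,E_{r-i,k}.
\end{equation}
This holds because the $(r-1)$-st elementary symmetric function with $x_l^k$ omitted is $\sum_{i=1}^rx_l^{(i-1)k}E_{r-i,k}$.

The classes $E_{r,M-2}$ are squares, so $Q_1$ and $Q_2$ kill them. By (\ref{cartaneq}) and (\ref{powereq}), $P$ acts on squares as a derivation, and sends $x_i^{M-2}$ to $x_i^{M+4}$. By (\ref{digiteq}), $S_{M+4}=S_{2M+2}=S_{3M}=0$. So (\ref{newtoneq}) gives
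\[
PE_{r,M-2}=0\quad(r\leq3),\qquad Pc=a.
\]
It follows that $Q_1$, $P$ and $Q_2$ kill $a$. Also $Q_1b=a$, while $Pb$ and $Q_2b$ are multiples of $S_{4M+1}=0$ and $S_{4M+2}=0$.

Write $E_r=E_{r,M-3}$. Since $S_{M+4}=S_{2M+1}=0$, formula (\ref{newtoneq}) gives
\[
Q_2E_1=Q_2E_2=0,\qquad Q_2E_3=S_{3M-2},\qquad Q_2E_4=S_{3M-2}E_1+b.
\]
As $E_1=S_{M-3}$ and $Q_2S_{3M-9}=S_{3M-2}$, we get $Q_2y=b$. This proves (1).

The classes
\[
1,\quad E_1,\quad E_2,\quad E_3,\quad S_{3M-9},\quad y,\quad E_{r,M-2}\ \ (1\leq r\leq4)
\]
span a subcoalgebra. Let $C(M)$ be the $\Lambda$-module that they generate. It is again a subcoalgebra, since the coproduct is $\Lambda$-linear. We have $\Lambda=B\oplus BQ_2$, and $B$ lies in degrees $0,3,6,9$. We list the possible values of $e$ for each generator.
\begin{itemize}
\item The classes $E_{r,M-2}$ give $e\in\{2,4,6,8\}$.
\item The class $E_1$ is killed by $Q_1$, $P$ and $Q_2$, because $S_M=S_{M+3}=S_{M+4}=0$. It gives $e=3$.
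\item We have $Q_2E_2=0$ and $Q_1E_2=S_{2M-3}$. So $PQ_1E_2$ is a multiple of $S_{2M+3}=0$, and $E_2$ gives $e\in\{0,3,6\}$.
\item The operation $Q_2$ sends $E_3$ and $S_{3M-9}$ to $S_{3M-2}$. This class is killed by $Q_1$, and also by $P$ since $S_{3M+4}=0$. So these two generators give $e\in\{0,2,3,6,9\}$.
\item By (1), the class $y$ gives $e\in\{2,3,5,6,9,12\}$.
\end{itemize}
This proves (2).
\end{proof}

Let $R(M)$ be the dual of $C(M)$. It is a quotient $\Lambda$-algebra of $H_\ast X$. Let $V(M)$ be the dual of the span of $a,b,c$. It is a quotient $\Lambda$-module of $R(M)$ on which $Q_2$ acts trivially, and as a $B$-module
\begin{equation}\label{veq}
V(M)\cong\Sigma^{4M-11}(B_\ast/\F).
\end{equation}

Next we lift $V(M)$ to $H_\ast X$ as a $B$-module. Write $2M=2^k$, and consider the real regular representation of $(\Z/2)^k$. Its nonzero Stiefel-Whitney classes of positive degree are the Dickson invariants $D_0,\ldots,D_{k-1}$, defined by
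\begin{equation}\label{dicksoneq}
\prod_{x\in H^1(B(\Z/2)^k)}(T+x)=T^{2M}+\sum_{i=0}^{k-1}D_iT^{2^i}.
\end{equation}
They are algebraically independent, and $D_i$ has degree $2M-2^i\geq M$ (cf. \cite{Wil83}). The representation is therefore spin, and its class $\frac{p_1}{2}$ vanishes mod $2$. Since $H^4(B(\Z/2)^k;\Z)$ is killed by $2$, the representation is string. We obtain a map of $A$-algebras
\[
H^\ast(\BString)\longrightarrow D(M)=\F[D_0,\ldots,D_{k-1}].
\]
A monomial in $D(M)$ of degree strictly between $2M$ and $4M$ is either $D_iD_l$, of degree $4M-2^i-2^l$, or $D_{k-1}^2D_i$, of degree $4M-2^i$. In particular,
\begin{equation}\label{degreeeq}
\begin{gathered}
D(M)^{4M-11}=D(M)^{4M-13}=0,\\
D(M)^{4M-9}=\F\{D_0D_3\},\qquad D(M)^{4M-12}=\F\{D_2D_3\}.
\end{gathered}
\end{equation}
Let $\omega\in H_{4M-2}X$ be the functional which maps a cohomology class to $D(M)$ and takes the coefficient of $D_0^2$.

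\begin{proposition}\label{liftprop}
The elements $\omega$, $Q_1\omega$, $P\omega$ span a $B$-submodule of $H_\ast X$ which maps isomorphically onto $V(M)$.
\end{proposition}

\begin{proof}
The functional $Q_1P\omega$ factors through $D(M)^{4M-11}=0$, so the span is a $B$-submodule. The only nonzero Stiefel-Whitney class of odd degree of the regular representation is $D_0$. By Newton's formula, $S_{2M-1}$ therefore maps to $D_0$, and $a=S_{2M-1}^2$ maps to $D_0^2$. By Proposition \ref{classprop} (1),
\[
\langle a,\omega\rangle=\langle b,Q_1\omega\rangle=\langle c,P\omega\rangle=1.\qedhere
\]
\end{proof}

We now take products. Fix an integer $j\geq1$ and a power of two $M_1\geq128$ with $M_1>12j$. Put
\[
M_l=2^{l-1}M_1\quad(1\leq l\leq j),\qquad N=4(M_1+\cdots+M_j)=4M_1(2^j-1).
\]
A subscript $l$ on $a,b,c,y,\omega$ refers to $M_l$. Set
\[
R=R(M_1)\otimes\cdots\otimes R(M_j),\qquad V=V(M_1)\otimes\cdots\otimes V(M_j),
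\]
and let $q:R\to V$ be the projection. The iterated diagonal gives a map of $\Lambda$-algebras $H_\ast X\to R$. Let $\iota_l:V(M_l)\to L$ be the lift of Proposition \ref{liftprop} followed by $\pr$. Let $\iota:V\to L$ be the product of the $\iota_l$, which is a $B$-map.

\begin{proposition}\label{productprop}
\begin{enumerate}
\item The algebra $R$ is zero in degrees $1,\ldots,57$, and $H_\ast X\to R$ factors through a map of $\Lambda$-algebras $\psi:L\to R$.
\item The composite $q\psi\iota$ is the identity of $V$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Proposition \ref{classprop} (2), each positive degree of $R$ is at least $M_1-12>57$. It is congruent to $-e$ modulo $M_1$, for some $e$ with $0\leq e\leq12j<M_1$ and $e\neq1$. On the other hand, a number $2^i-1\geq M_1-12$ is congruent to $-1$ modulo $M_1$. So $R$ vanishes in all the degrees listed in (\ref{kereq}), and (1) follows.

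For (2), take $f_l\in\{a_l,b_l,c_l\}$ and $\chi_l\in\{\omega_l,Q_1\omega_l,P\omega_l\}$. We must prove
\begin{equation}\label{paireq}
\langle f_1\cdots f_j,\chi_1\cdots\chi_j\rangle=\prod_{l=1}^j\langle f_l,\chi_l\rangle.
\end{equation}
The class $f_l$ lies in the subcoalgebra $C_l'$ spanned by $1$, $a_l$, $b_l$ and the $E_{r,M_l-2}$ with $1\leq r\leq4$. For $l<j$, every element of $C_l'$ of positive degree maps to zero in $D(M_j)$. Indeed, $a_l$ and the $E_{r,M_l-2}$ are squares of classes of positive degree less than $2M_l\leq M_j$, and $b_l$ has odd degree less than $2M_j-1$.

Expand the left side of (\ref{paireq}) as
\[
\big\langle\Delta f_1\cdots\Delta f_j,\ (\chi_1\cdots\chi_{j-1})\otimes\chi_j\big\rangle.
\]
The functional $\chi_j$ factors through $D(M_j)$. So for $l<j$ only the term $f_l\otimes1$ of $\Delta f_l$ contributes. As $\chi_j$ has degree at least $4M_j-8$, only the term $1\otimes f_j$ of $\Delta f_j$ then contributes. Now (\ref{paireq}) follows by induction on $j$.
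\end{proof}

Thus $V$ is a summand of $L$ over $B$. The relation $Q_2y=b$ prevents many of its cohomology classes from extending to $\Lambda$.

\begin{proposition}\label{vanishprop}
If $t>N-8j+12s$, then the homomorphism
\[
q_\ast\res_B:H^{s,t}(\Lambda;R)\longrightarrow H^{s,t}(B;V)
\]
is zero.
\end{proposition}

\begin{proof}
Let $Z_l$ be the kernel of $Q_2$ on $R(M_l)$. It is a $\Lambda$-submodule. For $m\geq0$, let $F_m\subset R$ be spanned by the tensors having at most $m$ factors outside the respective $Z_l$, and put $F_{-1}=0$. The $F_m$ are $\Lambda$-submodules. We need two facts about them.

First, for $m\geq0$,
\begin{equation}\label{filteq}
Q_2\gamma\in F_{m-1}\quad\Longrightarrow\quad\gamma\in F_m+Q_2R.
\end{equation}
To see this, choose a graded complement $Z_l'$ of $Z_l$. Regard $R(M_l)$ as the complex $Q_2:Z_l'\to Z_l$, in weights $1$ and $0$. Its homology lies in weight $0$, so the same holds for the tensor product $(R,Q_2)$. The submodule $F_m$ is the part of weight at most $m$. If $Q_2\gamma\in F_{m-1}$, the components of $\gamma$ of weight greater than $m$ are cycles, hence boundaries. This proves (\ref{filteq}).

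Second, $Z_l$ annihilates $b_l=Q_2y_l$ and $a_l=Q_2Q_1y_l$. Its image in $V(M_l)$ therefore lies in the bottom degree $4M_l-8$. The top degree of $V(M_l)$ is $4M_l-2$, so
\begin{equation}\label{boundeq}
q(F_m)\text{ lies in degrees at most }N-8j+6m.
\end{equation}

Represent a class in $H^{s,t}(\Lambda;R)$ by a cocycle $\gamma=\sum_{i=0}^sv^i\gamma_i$ in the complex (\ref{koszuleq}). Here $\gamma_i\in R[u,h]$ has degree $s-i$ in $u,h$. With $\gamma_{s+1}=0$, the cocycle condition gives
\[
Q_2\gamma_i=\partial_0\gamma_{i+1}\qquad(0\leq i\leq s).
\]
We modify $\gamma$ by descending induction on $i$. Suppose $\gamma_{i+1}\in F_{s-i-1}[u,h]$, as is the case for $i=s$. By (\ref{filteq}) we can write $\gamma_i=\gamma_i'+Q_2\eta$ with $\gamma_i'\in F_{s-i}[u,h]$. If $i\geq1$, add the coboundary $\partial(v^{i-1}\eta)$ to $\gamma$. This replaces $\gamma_i$ by $\gamma_i'$ and otherwise changes only $\gamma_{i-1}$, so the induction continues. At $i=0$ we obtain
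\[
\gamma_0\in(F_s+Q_2R)[u,h].
\]
The image of our class is represented by $q(\gamma_0)$. Since $Q_2$ acts trivially on $V$, this cocycle lies in $q(F_s)[u,h]$. By (\ref{boundeq}), each of its nonzero terms has internal degree at most $N-8j+6s+6s<t$. Hence $q(\gamma_0)=0$.
\end{proof}

We can now define $z$. Let $\sigma_l\in\tH^{-1,4M_l-11}(B;V(M_l))$ correspond to $\delta^{-1}(1)$ under (\ref{veq}), and let
\[
\sigma=\sigma_1\times\cdots\times\sigma_j\in\tH^{-j,\,N-11j}(B;V).
\]
By (\ref{shifteq}), multiplication by $\sigma$ is an isomorphism $\tH^{s+j}(B)\to\tH^s(B;V)$. In particular, no monomial in $u$ and $h$ annihilates $\sigma$. Put
\begin{equation}\label{zeq}
\begin{split}
\theta&=\iota_\ast(h^{j-1}\sigma)\in\tH^{-1,\,N-5j-6}(B;L),\\
z&=\tr_2\tr_1(\theta)\in\tH^{-1,\,N-5j-20}(\Gamma;L).
\end{split}
\end{equation}

\begin{proposition}\label{nonzeroprop}
Let $\lambda\in H^s(\Gamma;L)$, $s\geq1$, satisfy $\psi_\ast\res_B(\lambda)=u^ih^{s-i}\cdot1$ in $H^s(B;R)$. If $j>2s+12+i$, then $\res_\Lambda(\lambda z)\neq0$. In particular, for $j\geq34$,
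\begin{equation}\label{keyeq}
zw=0,\qquad \res_\Lambda(z\,d_2w)\neq0.
\end{equation}
\end{proposition}

\begin{proof}
Put $\eta=\tr_1(\res_B(\lambda)\theta)$. Then $\tr_2(\eta)=\lambda z$, and $v\eta=0$ because $\res_B(v)=0$. Suppose that $\res_\Lambda(\lambda z)=0$. By Proposition \ref{transferprop} (1),
\[
\tr_1\big(h^7\res_B(\lambda)\theta\big)=h^7\eta=0.
\]
By (\ref{gysineq}), the class $h^7\res_B(\lambda)\theta$ is the restriction of a class in $H^{s+6}(\Lambda;L)$. Apply the ring map $\psi$ and then $q$. By Proposition \ref{productprop} (2), the nonzero class
\[
u^ih^{s-i+j+6}\sigma\in H^{s+6}(B;V)
\]
lies in the image of $H^{s+6}(\Lambda;R)$. Its internal degree is $N-8j+3(j-i)+6(s+6)$. Since $j-i>2(s+6)$, this contradicts Proposition \ref{vanishprop}.

By (\ref{weq}), $zw=\tr_2\tr_1(\res_B(w)\theta)=0$. By Proposition \ref{productprop} (1), the augmentation of $R$ induces an isomorphism $H^{10,57}(B;R)\cong H^{10,57}(B)$. So (\ref{weq}) and (\ref{reseq}) give $\psi_\ast\res_B(d_2w)=uh^9\cdot1$. The first assertion, with $s=10$ and $i=1$, completes the proof of (\ref{keyeq}).
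\end{proof}

This already gives non-bounding manifolds. To reach every large dimension, we multiply $z$ by eighth powers. Let $m_k\in H_{32k}(MO)$ be the Hurewicz image of $(\mathbb{R}P^{4k})^8$, for $k\geq1$.

\begin{proposition}\label{polyprop}
The classes $m_k$ are $A_\ast$-comodule primitives in $H_\ast X\subset H_\ast(MO)$. Every nonzero homogeneous polynomial in the $m_k$ acts injectively on $H^\ast(\Lambda;H_\ast X)$.
\end{proposition}

\begin{proof}
Let $\nu$ be the ring endomorphism of $H^\ast(BO)$ dual to squaring in $H_\ast(BO)$. It satisfies $\nu\Sq^{2i}=\Sq^i\nu$ and $\nu\Sq^{2i+1}=0$. So $\ker\nu^3$ is an $A$-stable ideal, and it contains all classes of degrees $1$, $2$ and $4$. By Stong's theorem, eighth powers in $H_\ast(BO)$ annihilate the kernel of $H^\ast(BO)\to H^\ast(\BString)$. Hence $m_k\in H_\ast X$. It is primitive because it is a Hurewicz image in $H_\ast(MO)$.

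Let $\F[\mathbf t]=\F[t_1,t_2,\ldots]$, with $t_k$ of degree $4k$. Evaluation of the multiplicative class $\prod_i\big(1+\sum_kt_kx_i^{4k}\big)$ defines a ring homomorphism $\phi:H_\ast X\to\F[\mathbf t]$. The coefficients of this class are fourth powers, so they are killed by $Q_1$, $P$ and $Q_2$. Thus $\phi$ is $\Lambda$-linear for the trivial action on $\F[\mathbf t]$. The value $\phi(m_k)$ is the eighth power of the coefficient of $x^{4k}$ in $(1+\sum_it_ix^{4i})^{-4k-1}$. This coefficient is $t_k$ plus a polynomial in $t_1,\ldots,t_{k-1}$. So the $\phi(m_k)$ are algebraically independent.

Composing the diagonal with $1\otimes\phi$ gives a map of $\Lambda$-algebras $\Phi:H_\ast X\to(H_\ast X)[\mathbf t]$. It induces a ring homomorphism
\[
\Phi_\ast:H^\ast(\Lambda;H_\ast X)\longrightarrow H^\ast(\Lambda;H_\ast X)[\mathbf t],
\]
which is injective because setting $\mathbf t=0$ recovers the identity. Let $m$ be a nonzero homogeneous polynomial in the $m_k$. The part of $\Phi(m)$ of highest degree in $\mathbf t$ is the nonzero polynomial $\phi(m)\in\F[\mathbf t]$. Hence $\Phi(m)$ is not a zero divisor, and neither is $m$.
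\end{proof}

We now assemble these propositions.

\begin{proof}[Proof of Theorem \ref{mainthm}]
Take $M_1=2^{10}$ and $34\leq j\leq65$, so that $M_1>12j$. The class $z$ of (\ref{zeq}) has internal degree
\[
n_j=2^{12}(2^j-1)-5j-20<2^{77}.
\]
The numbers $n_j$ run through all residues modulo $32$. Given $n\geq2^{77}$, choose $j$ so that $n=n_j+32k$ for an integer $k$. Then $k\geq(n-2^{77})/32$.

Let $f$ represent $z$. Let $U$ be the space of homogeneous polynomials of degree $32k$ in $m_1,m_2,\ldots$, which has dimension $p(k)$. For $m\in U$, the element $\pr(m)\in L$ is $\Gamma$-invariant. So $\pr(m)f$ is a $\Gamma$-map, and it represents $mz\in\tH^{-1,n}(\Gamma;L)$. Let $K_n$ be the image of the homomorphism
\[
U\longrightarrow\Omega_n^{String},\qquad m\longmapsto x(\pr(m)f).
\]
Properties (1) and (2) hold by the construction of $x(-)$.

Let $m\neq0$. Under (\ref{e2eq}), the map $\res_\Lambda$ factors through ring homomorphisms
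\[
E_2(X)\longrightarrow H^\ast(\Lambda;H_\ast X)\longrightarrow H^\ast(\Lambda;L).
\]
By (\ref{keyeq}), the class $z\,d_2w\in E_2^9(X)$ has nonzero image in the middle term. By Proposition \ref{polyprop}, so does $mz\,d_2w$. As $mzw=0$, we have
\[
d_2(mz\cdot w)=0\neq mz\cdot d_2w.
\]
By Proposition \ref{criterionprop}, the class $x(\pr(m)f)$ is nonzero in $\tmf_n(X)$. This proves (3), and shows that $K_n\cong U$ has rank $p(k)$. Any manifold representing a nonzero element of $K_n$ satisfies the first assertion of the theorem.
\end{proof}

\section{Proof of Theorem \ref{finitethm}}\label{sec: pffinite}

Let $g\in\Ext_A^{4,24}(\F,\F)$ be the standard class, represented by $h_{2,1}^4$ in the May spectral sequence. It restricts to $h^4$ in $H^\ast(B)$ (cf. \cite{MPT71}). The $3$-line of $E_2(X)$ has $g$-power torsion of unbounded order.

\begin{proposition}\label{torsionprop}
For every $r\geq0$ there is a class in $E_2^3(X)$ which is killed by some power of $g$, but not by $g^r$.
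\end{proposition}

\begin{proof}
Take $j>8(r+1)+12$, choose $M_1$ accordingly, and let $z$ be as in (\ref{zeq}). Then $gz\in E_2^3(X)$, and $g^r\cdot gz\neq0$ by Proposition \ref{nonzeroprop}. We show that $g^jz=0$.

Fix $l$, and write $M=M_l$ and $\omega=\omega_l$. Regard $T$ in (\ref{dicksoneq}) as a one-dimensional class. The left side is a product of such classes, so its image under any Steenrod operation is divisible by it. The images of the right side under $Q_1$, $P$ and $Q_2$ have degree less than $2M$ in $T$, so they vanish. Comparing coefficients, we find that the only nonzero values of these three operations on the $D_i$ are
\[
Q_1D_2=D_0,\qquad Q_2D_3=D_0,\qquad PD_3=D_1.
\]
In particular, $Q_1(D_0D_3)=0$, $P(D_2D_3)=D_1D_2$ and $Q_1Q_2(D_2D_3)=D_0^2$.

Let $\omega'\in H_{4M-6}X$ be the functional which takes the coefficient of $D_1D_2$. By these formulas and (\ref{degreeeq}),
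\[
Q_1\omega'=Q_2\omega'=0,\qquad P\omega'=Q_2Q_1\omega.
\]
So $hQ_1\omega+v\omega'$ is a cocycle in the complex (\ref{koszuleq}) for $H_\ast X$. Its restriction to $B$ is $hQ_1\omega$. In $V(M)$, this represents the unique nonzero class of bidegree $(1,4M+1)$, namely $h^2\sigma_l$. Therefore $(\iota_l)_\ast(h^2\sigma_l)$ is the restriction of a class in $H^1(\Lambda;L)$.

Taking the product over $l$ and multiplying by a power of $h$, we see that $\iota_\ast(h^{5j-1}\sigma)=h^{4j}\theta$ is a restriction from $\Lambda$. By (\ref{gysineq}),
\[
g^jz=\tr_2\tr_1(h^{4j}\theta)=0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{finitethm}]
Suppose that $H^\ast X$ is a direct sum of suspensions of finitely generated $A$-modules $W_1,\ldots,W_d$, each of which occurs. By Theorem \ref{penthm}, $H^\ast X=A\otimes_\Gamma L^\ast$, where $L^\ast$ is the dual of $L$. A finitely generated summand of $H^\ast X$ lies in $A\otimes_\Gamma W$ for some finite $\Gamma$-submodule $W\subset L^\ast$, and it is then a summand of $A\otimes_\Gamma W$. The space
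\[
\Ext_A^{3,\ast}(A\otimes_\Gamma W,\F)=\Ext_\Gamma^{3,\ast}(W,\F)
\]
is finite dimensional, because $\Gamma$ and $W$ are finite. So each $\Ext_A^{3,\ast}(W_i,\F)$ is finite dimensional. A single power $g^r$ therefore kills all the $g$-power torsion in these $d$ spaces. It then kills all the $g$-power torsion in $E_2^3(X)=\Ext_A^3(H^\ast X,\F)$, which contradicts Proposition \ref{torsionprop}.

The statement about spectra follows by taking cohomology, since $H^\ast X$ has finite type.
\end{proof}

\end{document}
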